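\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\data}{\texttt{data}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divo}{div}

\title[Double phase with smooth coefficient]{Regularity for double phase functionals\\ with smooth coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study minimizers of functionals modelled on
$$w\mapsto\int(|Dw|^p+a(x)|Dw|^q)\,dx\,,\qquad 1<p<q\,,$$
when the coefficient $a\ge0$ has an arbitrary degree of smoothness $\alpha>0$. Bounded minimizers are H\"older continuous and satisfy Harnack's inequality if $q\le p+\alpha$, hence for all exponents if $a\in C^\infty$. Their gradient is H\"older continuous outside a closed set of dimension at most $n-2$, which is empty if $q\le p+2$. In the class considered, both the dimension $n-2$ and the threshold $p+2$ are optimal, already for polynomial coefficients. In the vectorial case the model functional itself has non-Lipschitz minimizers with a polynomial coefficient.
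\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and results}
This paper concerns Zhikov's double phase integral \cite{Z}
\begin{equation}\label{model}
\mathcal P(w,\Omega):=\int_\Omega H(x,Dw)\,dx\,,\qquad H(x,z):=|z|^p+a(x)|z|^q\,,
\end{equation}
when the coefficient is better than Lipschitz. Here $\Omega\subset\R^n$ is bounded and open, $n\ge2$, $1<p<q$, and
$$0\le a\in C^\alpha(\R^n):=C^{k,\alpha-k}(\R^n)\,,\qquad k<\alpha\le k+1\,,\quad k\in\{0,1,2,\dots\}\,.$$
The regularity of a minimizer $u$ depends on a balance between $q-p$ and $\alpha$, expressed by one of the conditions
\begin{align}
&u\in L^\infty(\Omega)&&\text{and}&&q\le p+\alpha\,,\label{b1}\\
&p>n&&\text{and}&&q/p\le1+\alpha/n\,,\label{b2}\\
&u\in C^{0,\gamma}(\Omega),\ \gamma\in(0,1),&&\text{and}&&q<p+\alpha/(1-\gamma)\,.\label{b3}
\end{align}
For $\alpha\le1$, each of them implies that $Du$ is locally H\"older continuous. This is due to Colombo \& Mingione \cite{CM1,CM2} and Baroni, Colombo \& Mingione \cite{BCM}. The examples in \cite{ELM,BDS} show that bounds of this kind are necessary.

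The three conditions make sense for every $\alpha>0$, and they put no restriction on $q$ when $a\in C^\infty$. Borowski \cite{B} recently excluded the Lavrentiev phenomenon for $q\le p+\alpha\max\{1,p/n\}$ and every $\alpha>0$, a range which is sharp for $p\le n$. He posed the $C^{0,\beta}$- and $C^{1,\beta}$-regularity of minimizers as an open problem. The available gradient theory, due to H\"ast\"o \& Ok \cite{HO1,HO2}, goes past Lipschitz coefficients through the condition
\begin{equation}\label{Zcl}
a(x)\le c\,(a(y)+|x-y|^\alpha)
\end{equation}
of \cite{BCFM}. Non-negative $C^\alpha$-functions satisfy \eqref{Zcl} if $\alpha\le2$, but $a(x)=x_1^2$ violates it for every $\alpha>2$. That theory therefore draws no benefit from smoothness beyond $C^{1,1}$.

We show that the H\"older theory extends to every $\alpha$, that the gradient theory does not, and we determine how large the set is on which it can fail. We consider
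\begin{equation}\label{funF}
\mathcal F(w,\Omega):=\int_\Omega F(x,Dw)\,dx\,,\qquad F(x,z):=|z|^p+G(x,z)\,,
\end{equation}
where $G(x,\cdot)\in C^2(\R^n\setminus\{0\})$ and
\begin{equation}\label{assG}
\begin{cases}
\,G(x,tz)=|t|^qG(x,z)\\
\,\nu a(x)|\xi|^2\le\langle\partial^2G(x,z)\xi,\xi\rangle\le La(x)|\xi|^2\\
\,\|\partial^2G(\cdot,z)\|_{C^\alpha(\R^n)}\le L
\end{cases}
\end{equation}
for $x,\xi\in\R^n$, $t\in\R$ and $|z|=1$. The symbol $\partial$ denotes differentiation in $z$, and $0<\nu\le L$. The choice $G=a(x)|z|^q$ gives \eqref{model}.

\begin{definition}
A function $u\in W^{1,1}(\Omega)$ is a local minimizer if $H(\cdot,Du)\in L^1(\Omega)$ and $\mathcal F(u,\Omega)\le\mathcal F(w,\Omega)$ for all $w\in W^{1,1}(\Omega)$ such that $u-w$ has compact support in $\Omega$.
\end{definition}

We let $\Sigma_a$ be the set of points at which $a$ vanishes with order $m<\min\{\alpha,q-p\}$, and at which its Taylor polynomial of degree $m$ is not a multiple of the $m$-th power of a linear form. Since $a\ge0$, such an $m$ is even and $m\ge2$.

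\begin{theorem}[Maximal regularity]\label{main1}
Let $u$ be a local minimizer of \eqref{funF} under \eqref{assG}, and assume one of \eqref{b1}--\eqref{b3}, with any $\alpha>0$. Then $Du$ is H\"older continuous in a neighbourhood of each point of $\Omega\setminus\Sigma_a$. The set $\Sigma_a$ is contained in a countable union of $(n-2)$-dimensional $C^1$-submanifolds, and it is empty if $q\le p+2$.
\end{theorem}

Thus, for $a\in C^\infty$ and all $p<q$, the singular set of a bounded minimizer is closed and has dimension at most $n-2$. In the plane it is countable. If $a=f^2$, with $f$ smooth and $Df\ne0$ on $\{f=0\}$, there are no singular points, however large $q$ is.

H\"older continuity of $u$ has no exceptional set, and only requires growth conditions.

\begin{theorem}[H\"older continuity and Harnack inequality]\label{main2}
Let $u$ be a local minimizer of $w\mapsto\int F(x,w,Dw)\,dx$, where $F$ is a Carath\'eodory function with $\nu H(x,z)\le F(x,v,z)\le LH(x,z)$. Assume one of \eqref{b1}--\eqref{b3}, with any $\alpha>0$. There are $\beta\in(0,1)$ and $c\ge1$, depending only on $\data$, such that
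\begin{equation}\label{decay}
\osc_{B_\varrho}u\le c\,(\varrho/r)^\beta\osc_{B_r}u
\end{equation}
for concentric balls $B_\varrho\subset B_r\subset\Omega$ with $r\le1$. If $u\ge0$ in $B_{32R}\subset\Omega$ and $32R\le1$, then $\sup_{B_R}u\le c\inf_{B_R}u$.
\end{theorem}

The symbol $\data$ is defined in Section \ref{notation}. For $\alpha\le1$ see \cite{BCM1,CM1,BCM}. The closest result for other coefficients is that of Adamadze, Diening, Kopaliani \& Ok \cite{ADKO}, who prove H\"older continuity under a Muckenhoupt type condition on the integrand $H$. That condition is tied to the boundedness of the maximal operator on the energy space. The latter fails for $a=(x_1)_+^\alpha$ when $q/p>1+\alpha/n$, a situation allowed by \eqref{b1} if $p<n$.

The exceptional set in Theorem \ref{main1} cannot be removed.

\begin{theorem}[Singular minimizers]\label{main3}
Let $p>1$. In each of the following cases there are an integrand $G$, which is a quadratic form in $x$ and satisfies \eqref{assG} for $x\in B_1$, and a bounded local minimizer $u$ of \eqref{funF} in $B_1$, with the stated properties.
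\begin{itemize}
\item[(i)] Let $n\ge2$ and let $q$ be large in terms of $n,p$. Then $a=x_1^2+x_2^2$, and $Du$ is unbounded near every point of $\Sigma_a\cap B_1=\{x_1=x_2=0\}\cap B_1$.
\item[(ii)] Let $q>p+2$ and $\gamma,\eps\in(0,1)$, and let $n$ be large in terms of $p,q,\gamma,\eps$. Then $a$ is a positive definite quadratic form,
$$|\partial^2(G(x,z)-a(x)|z|^q)|\le\eps a(x)|z|^{q-2}\,,$$
and $u$ is not of class $C^{0,\gamma}$ near the origin.
\end{itemize}
\end{theorem}

Part (i) shows that the dimension $n-2$ is attained. Part (ii) shows that $p+2$ is the exact dimension-free threshold for everywhere regularity, even arbitrarily close to the model integrand. For vector-valued maps no perturbation of the model is needed.

\begin{theorem}[The vectorial model]\label{main4}
Let $p>1$. There are $N\ge2$ and a quartic polynomial $a\ge0$ on $\R^{N+1}$ such that, for all large $q$, the functional \eqref{model} has a bounded local minimizer $u\colon B_1\subset\R^{N+1}\to\R^N$ which is not Lipschitz continuous near the origin.
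\end{theorem}

\begin{remark}
One case is not decided here. We do not know whether a \emph{scalar} minimizer of the \emph{exact} model \eqref{model} can be singular at a point of $\Sigma_a$. By Theorems \ref{main3} and \ref{main4}, a proof that it cannot would have to use both of these features.
\end{remark}

We close with an outline of the proofs. The plan is the one of \cite{BCM}: separate the phases on each ball, apply a quantitative harmonic approximation in the $p$-phase, and stop at an exit time, after which the other phase persists on all smaller balls. For $\alpha>2$ a new regime appears, in which $a$ is large and yet vanishes. We therefore first separate the phases according to $\sup a$, rather than $\inf a$. If $\sup a$ is large, then $a$ is close to a polynomial on all smaller scales, and is a Muckenhoupt weight there (Section \ref{phases}). The link between smooth coefficients and Muckenhoupt weights was discovered by Borowski \cite{B}. It leads to Theorem \ref{main2} in Section \ref{first}.

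Sections \ref{quant} and \ref{exit} give a criterion for gradient regularity. The approximation lemma there has a power rate, as in \cite{BCM}, but is proved in the uniform norm. In Section \ref{blow} we verify the criterion outside $\Sigma_a$ by blow-up and a Liouville theorem. The latter uses the integration by parts device of Ladyzhenskaya \& Ural'tseva \cite{LU}, in the directions along which the limit weight is constant. The examples in Section \ref{examples} come from homogeneous subsolutions. The one for Theorem \ref{main3}(ii) is modelled on Meyers' example \cite{M}.

\section{Notation and preliminaries}\label{notation}
The letter $c$ stands for a constant larger than one that may change from line to line. We put $[a]_\alpha:=[D^ka]_{0,\alpha-k}$ and $\alpha_0:=\min\{1,\alpha\}$. Conditions \eqref{b1}--\eqref{b3} and the set $\Sigma_a$ are unaffected if $\alpha$ is replaced by $\min\{\alpha,q-p\}$. In Sections \ref{phases}--\ref{blow} we may therefore assume
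\begin{equation}\label{alpha}
k<\alpha\le q-p<q-1\,.
\end{equation}
For a ball $B_r\subset\Omega$ we set $\lambda(B_r):=r^{-1}\osc_{B_r}u$. Each of \eqref{b1}--\eqref{b3} implies
\begin{equation}\label{Lambda}
\Lambda:=\sup\{r^\alpha\lambda(B_r)^{q-p}\,:\,B_r\subset\Omega,\ r\le1\}<\infty\,.
\end{equation}
For \eqref{b2} this is Morrey's inequality $\lambda(B_r)\le cr^{-n/p}\|Du\|_{L^p(B_r)}$. We let
$$\data:=(n,p,q,\alpha,\nu,L,\|a\|_{C^\alpha},\Lambda)\,.$$
Unless otherwise stated, constants in Sections \ref{first}--\ref{exit} depend only on $\data$. By Euler's identities, \eqref{assG} implies $F\approx H$, and $G(\cdot,z)$, $\partial G(\cdot,z)$ are bounded in $C^\alpha$ for $|z|=1$.

We use four known facts.

\smallskip
(F1) \emph{Caccioppoli's inequality} \cite[Proposition 3.1]{BCM}. If $v$ is a bounded local minimizer of an integrand lying between $\nu$ and $L$ times $|z|^p+b(x)|z|^q$, with $0\le b\in L^\infty$, then
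$$\int_{B_t}(|Dw|^p+b|Dw|^q)\,dx\le c(n,p,q,\nu,L)\int_{B_s}\Big(\frac{w^p}{(s-t)^p}+\frac{b\,w^q}{(s-t)^q}\Big)dx$$
for $w=(v-h)_\pm$, $h\in\R$ and $t<s$.

(F2) \emph{The weighted Sobolev inequality} \cite{FKS}. If $b$ is an $A_q$-weight, there are $\chi>1$ and $c$, depending on $n,q$ and the $A_q$-constant, such that
$$\Big(\frac1{b(B_2)}\int|f|^{q\chi}b\,dx\Big)^{1/\chi}\le\frac c{b(B_2)}\int|Df|^qb\,dx$$
for $f\in W^{1,1}$ with compact support in $B_2$. Here $b(E):=\int_Eb\,dx$.

(F3) \emph{Lieberman's estimate} \cite[Theorem 1.7]{L}. Let $g(t)=\theta t^{p-1}+(1-\theta)t^{q-1}$ with $\theta\in[0,1]$. Suppose that
$$\langle\partial\mathcal A(x,z)\xi,\xi\rangle\ge\nu\frac{g(|z|)}{|z|}|\xi|^2\,,\qquad|\partial\mathcal A(x,z)|\le L\frac{g(|z|)}{|z|}\,,$$
and $|\mathcal A(x,z)-\mathcal A(y,z)|\le L|x-y|^{\alpha_0}g(|z|)$. Then finite energy solutions of $\divo\mathcal A(x,Dv)=0$ in $B_1$ with $|v|\le1$ are bounded in $C^{1,\beta}(B_{1/2})$. The exponent $\beta>0$ and the bound depend only on $n,p,q,\nu,L,\alpha_0$. For $p$-harmonic functions we call this exponent $\beta_p\in(0,1)$.

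(F4) \emph{Boundary estimates} \cite[Chapter 7]{G}. A $p$-harmonic function in a ball with H\"older continuous boundary values is H\"older continuous up to the boundary. The exponent and the seminorm are controlled by $n,p$ and those of the boundary values.

\section{Two phases}\label{phases}
The next lemma describes the \emph{polynomial phase}, in which the supremum of the coefficient dominates the remainder in its Taylor expansion. Like the $(p,q)$-phase of \cite{BCM}, this phase passes to all smaller scales.

\begin{lemma}\label{poly}
Assume \eqref{alpha}. There is $K=K(n,\alpha)$ with the following property. Let $0\le b\in C^\alpha$, let $Q$ be a cube with side $\varrho$, and suppose that $A(Q):=\sup_Qb>K[b]_\alpha\varrho^\alpha$. Then
\begin{equation}\label{sub}
|\{x\in Q':b(x)\le tA(Q')\}|\le c(n,\alpha)\,t^{1/\alpha}|Q'|
\end{equation}
for all $t>0$ and all subcubes $Q'\subset Q$. Moreover, $b$ agrees on $Q$ with an $A_q$-weight whose constant depends only on $n,\alpha,q$.
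\end{lemma}

\begin{proof}
First suppose that $A(Q)>K_0[b]_\alpha\varrho^\alpha$, with $K_0=K_0(n,\alpha)$ large. Rescale $b/A(Q)$ to a function $f$ on the unit cube, so that $\sup f=1$ and $[f]_\alpha\le1/K_0$. The Taylor polynomial of degree $k$ of $f$ at any point differs from $f$ by at most $c/K_0$ on the cube. Since norms on polynomials of degree at most $k$ are equivalent,
\begin{equation}\label{jet}
1/c\le\sum_{j=0}^k|D^jf(y)|\le c\qquad\text{for all $y$ in the unit cube}.
\end{equation}
In particular, the derivatives of $f$ up to order $k$ have a universal modulus of continuity. We can thus divide the cube into a bounded number of cubes, on each of which $|\partial_e^jf|\ge1/c$ for some $j\le k$ and some unit vector $e$.

If $j=0$, the set $\{f\le t\}$ misses that cube for small $t$. If $j\ge1$, we use the classical sublevel estimate \cite{CCW}: if $|g^{(j)}|\ge1$ on an interval, then $|\{|g|\le t\}|\le c(j)t^{1/j}$. Applied on lines parallel to $e$, it gives \eqref{sub} for $Q'=Q$, because $j<\alpha$.

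Next, take a subcube of the unit cube with side $\tau$. By \eqref{jet} and Taylor's formula at its center, the supremum of $f$ on it is at least $\tau^k/c-c\tau^\alpha/K_0\ge\tau^\alpha/c_*$, with $c_*=c_*(n,\alpha)$. Hence, for $K:=c_*K_0$, every subcube of $Q$ satisfies the hypothesis used in the first part. This proves \eqref{sub}.

From \eqref{sub} we get
\begin{equation}\label{neg}
\int_{Q'}(A(Q')/b)^s\,dx\le c(n,\alpha,s)|Q'|\qquad\text{for }0<s<1/\alpha\,.
\end{equation}
By \eqref{alpha} we may take $s=1/(q-1)$, which gives the $A_q$-condition on subcubes of $Q$. Repeated even reflection across the faces of $Q$ extends $b$ to an $A_q$-weight on $\R^n$.
\end{proof}

\section{First regularity results and Theorem \ref{main2}}\label{first}
In this section $u$ is as in Theorem \ref{main2}.

\begin{lemma}[Growth]\label{growth}
Let $B_{4r}(x_0)\subset\Omega$ with $4r\le1$, and let $w=\pm u+\mathrm{const}$ be non-negative in $B_{4r}$. If $h>0$ and $|\{w\ge h\}\cap B_{2r}|\ge\theta|B_{2r}|$, then $w\ge\delta h$ in $B_r$, where $\delta=\delta(\data,\theta)\in(0,1)$.
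\end{lemma}

\begin{proof}
We may assume $h\le2\osc_{B_{4r}}u$, as otherwise $w\ge h/2$. The function $v(x):=w(x_0+rx)/h$ is a local minimizer in $B_4$ of an integrand lying between $\nu$ and $L$ times $|z|^p+b|z|^q$, where $b(x):=(h/r)^{q-p}a(x_0+rx)$. By \eqref{Lambda}, $[b]_\alpha\le c$. The same is true of $2^jv$ for $j\ge0$, with $b$ replaced by $2^{-j(q-p)}b$.

Put $A:=\sup_{[-4,4]^n}b$. Either $A\le c$ (the $p$-phase), or $A\ge1$ and Lemma \ref{poly} applies on $[-4,4]^n$ (the polynomial phase).

\emph{Step 1: Shrinking of level sets.} Let $E:=\{1/2<v<1\}\cap B_2$. By (F1),
$$\int_E(|Dv|^p+b|Dv|^q)\,dx\le c(1+A)\,.$$
In the $p$-phase this gives $\int_E|Dv|\,dx\le c|E|^{1-1/p}$. In the polynomial phase we use \eqref{neg}, with an exponent $s>1/(q-1)$, and find
$$\int_E|Dv|\,dx\le\Big(\int_E\frac bA|Dv|^q\,dx\Big)^{\frac1q}\Big(\int_E\Big(\frac Ab\Big)^{\frac1{q-1}}dx\Big)^{1-\frac1q}\le c|E|^{\kappa}$$
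for some $\kappa>0$. In both phases, De Giorgi's isoperimetric inequality yields
\begin{equation}\label{shrink}
|\{v\le1/2\}\cap B_2|\le c\,\theta^{-1}|E|^\kappa
\end{equation}
for some $\kappa=\kappa(\data)>0$.

\emph{Step 2: Critical density.} We claim that there is $\eps_*=\eps_*(\data)>0$ such that
\begin{equation}\label{crit}
|\{v<1\}\cap B_2|\le\eps_*\quad\Longrightarrow\quad v\ge1/2\ \text{ in }B_1\,.
\end{equation}
Let $h_j:=1/2+2^{-j-1}$, $r_j:=1+2^{-j}$, $E_j:=\{v<h_j\}\cap B_{r_j}$ and $\mu(E):=|E|+b(E)$. Multiply $\min\{1,(h_j-v)_+/(h_j-h_{j+1})\}$ by a cut-off function between $B_{r_{j+1}}$ and $B_{(r_j+r_{j+1})/2}$. The resulting function $f_j$ equals one on $E_{j+1}$ and vanishes outside $E_j$. By (F1),
\begin{equation}\label{fj}
\int(|Df_j|^p+b|Df_j|^q)\,dx\le c\,4^{qj}\mu(E_j)\,.
\end{equation}
Sobolev's inequality in $W^{1,1}$ and the bound $|z|\le1+|z|^p$ then give
\begin{equation}\label{unw}
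|E_{j+1}|\le c|E_j|^{1/n}\int|Df_j|\,dx\le c\,4^{qj}|E_j|^{1/n}\mu(E_j)\,.
\end{equation}
In the $p$-phase we have $\mu(E_j)\le c|E_j|$, and \eqref{crit} follows by the usual iteration.

In the polynomial phase put $y_j:=\mu(E_j)/A$. H\"older's inequality and \eqref{neg} give $|E_j|\le cy_j^{1/q}$ and $b(B_2)\approx A$. We estimate $|E_{j+1}|$ by \eqref{unw}, and $b(E_{j+1})$ by (F2) and \eqref{fj}. The result is
$$y_{j+1}\le c\,4^{qj}y_j^{1+1/(nq)}+c\,(4^{qj}y_j)^\chi\,.$$
Since $y_0\le2|E_0|$, we have $y_j\to0$ if $\eps_*$ is small. This proves \eqref{crit}.

\emph{Step 3: Conclusion.} Steps 1 and 2 apply to every $2^jv$, with the same constants. The sets $\{1/2<2^jv<1\}\cap B_2$ are disjoint, so that one of the first $J$ has measure at most $|B_2|/J$. For $J=J(\data,\theta)$ large, \eqref{shrink} gives $|\{2^{j+1}v<1\}\cap B_2|\le\eps_*$ for some $j<J$. Then \eqref{crit} gives $v\ge2^{-J-1}$ in $B_1$.
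\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Apply Lemma \ref{growth}, with $\theta=1/2$ and $2h=\osc_{B_{4r}}u$, to one of $u-\inf_{B_{4r}}u$ and $\sup_{B_{4r}}u-u$. This gives $\osc_{B_r}u\le(1-\delta/2)\osc_{B_{4r}}u$, and \eqref{decay} follows.

For Harnack's inequality we argue as in \cite{DT}. Let $x_0$ be the center of $B_R$. Iterating Lemma \ref{growth} with $\theta=4^{-n}$, we find $\xi=\xi(\data)$ with the following property: if $u\ge h$ in $B_\varrho(y)$, where $y\in B_{2R}$ and $\varrho\le R$, then $u\ge(\varrho/R)^\xi h/c$ in $B_{3R}(y)\supset B_R$.

Let $y$ maximize $(2R-|x-x_0|)^\xi u(x)$ in $B_{2R}$, and put $d:=2R-|y-x_0|$. Then $u\le2^\xi u(y)$ in $B_{d/2}(y)$, so that \eqref{decay} gives $u\ge u(y)/2$ in $B_{d/c}(y)$. Therefore
$$c\inf_{B_R}u\ge(d/R)^\xi u(y)\ge\sup_{B_R}u\,.\qedhere$$
\end{proof}

From now on $u$ is continuous. Hence \eqref{Lambda} improves to
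\begin{equation}\label{little}
\lim_{r\to0}r^\alpha\lambda(B_r(x))^{q-p}=0\qquad\text{for every }x\in\Omega\,.
\end{equation}
Under \eqref{b1} this follows from continuity, under \eqref{b2} from the absolute continuity of $\int|Du|^p\,dx$, and under \eqref{b3} from the strict inequality.

\section{Quantitative approximation}\label{quant}
In Sections \ref{quant}--\ref{blow}, $u$ is as in Theorem \ref{main1}. The size of the $q$-phase on a ball is measured by
$$\Theta(B_r):=\lambda(B_r)^{q-p}\sup_{B_r}a\,.$$

\begin{lemma}[Harmonic type approximation]\label{harm}
Let $B_r\subset\Omega$, $r\le1$ and $\Theta:=\Theta(B_r)\le1$. The $p$-harmonic function $h$ in $B_{r/2}$ with the boundary values of $u$ satisfies
$$\sup_{B_{r/2}}|u-h|\le c\,\Theta^\kappa\osc_{B_r}u\,,\qquad\kappa=\kappa(\data)\in(0,1)\,.$$
\end{lemma}

\begin{proof}
Rescale so that $r=1$ and $\osc_{B_1}u=1$. The integrand becomes $|z|^p+\tilde G(x,z)$, with $0\le\tilde G\le c\Theta|z|^q$. By (F1), $Du$ and $Dh$ are bounded in $L^p(B_{1/2})$. By \eqref{decay} and (F4), $[u-h]_{0,\beta;B_{1/2}}\le c$ for some $\beta=\beta(\data)>0$. By (F3), $|Dh|\le c/d$, where $d:=\dist(\cdot,\partial B_{1/2})$.

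Let $\eta\in(0,1)$ and $E:=\{u>h+\eta\}\cap B_{1/2}$. On $E$ we have $d\ge\eta^{1/\beta}/c$. Comparing $u$ with $\min\{u,h+\eta\}$ we obtain
$$\int_E(|Du|^p-|Dh|^p)\,dx\le c\,\Theta\int_E|Dh|^q\,dx\le c\,\Theta\eta^{-q/\beta}\,.$$
Test the equation of $h$ with $\varphi:=(u-h-\eta)_+$ and use the strict convexity of $|z|^p$. It follows that
$$\int_E(|Du|+|Dh|)^{p-2}|D\varphi|^2\,dx\le c\,\Theta\eta^{-q/\beta}\,.$$
Poincar\'e's inequality, together with H\"older's inequality if $p<2$, gives
$$\int_{B_{1/2}}\varphi^p\,dx\le c\,(\Theta\eta^{-q/\beta})^{\min\{1,p/2\}}\,.$$
If $\max(u-h)=3\eta$, then $\varphi\ge\eta$ on a ball of radius $\eta^{1/\beta}/c$. The left-hand side is then at least $\eta^{p+n/\beta}/c$, which forces $\eta\le c\Theta^\kappa$. The bound for $h-u$ is symmetric.
\end{proof}

Define the excess
$$e(B_\varrho):=\varrho^{-1}\min_{\ell\ \mathrm{affine}}\ \sup_{B_\varrho}|u-\ell|\,.$$
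Lemma \ref{harm} and the $C^{1,\beta_p}$-estimate for $h$ give $c_0=c_0(\data)$ such that
\begin{align}
\lambda(B_\varrho)&\le c_0\big[1+(r/\varrho)\Theta(B_r)^\kappa\big]\lambda(B_r)\,,\label{dec1}\\
e(B_\varrho)&\le c_0\big[(\varrho/r)^{\beta_p}+(r/\varrho)\Theta(B_r)^\kappa\big]\lambda(B_r)\,,\label{dec2}
\end{align}
whenever $\varrho\le r/4$ and $\Theta(B_r)\le1$.

\section{Exit times and a regularity criterion}\label{exit}
We set
$$\mathcal N(x,r):=r^\alpha+\sum_{j=1}^kr^j|D^ja(x)|\,.$$
By Taylor's formula there is $c_1=c_1(\data)\ge1$ such that $|a-a(x)|\le c_1\mathcal N(x,r)$ in $B_r(x)$. Also, $\mathcal N(x,\tau r)\le\tau^{\alpha_0}\mathcal N(x,r)$ for $\tau\le1$.

\begin{lemma}[$(p,q)$-phase]\label{pq}
Let $B_r(x)\subset\Omega$, $r\le1$, and suppose that
\begin{equation}\label{pqph}
a(x)\ge2c_1\mathcal N(x,r)\,.
\end{equation}
Then $Du$ is H\"older continuous in $B_{r/2}(x)$, and $\lambda(B_\varrho(x))\le c\lambda(B_r(x))$ for all $\varrho\le r$.
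\end{lemma}

\begin{proof}
In $B_r(x)$ we have $a\approx a(x)\ge r^\alpha$. For $|z|=1$, the function $f:=\partial G(\cdot,z)$ therefore satisfies $\sup_{B_r}|f|+r^\alpha[f]_\alpha\le ca(x)$. By interpolation, $r^{\alpha_0}[f]_{0,\alpha_0;B_r}\le ca(x)$.

Let $\lambda:=\lambda(B_r)>0$. The function $(u(x+r\,\cdot)-u(x))/(r\lambda)$ is bounded by one. It solves the equation in $B_1$ with the vector field
$$\mathcal A(y,z):=\frac{\partial F(x+ry,\lambda z)}{\lambda^{p-1}+a(x)\lambda^{q-1}}\,.$$
This field satisfies the assumptions of (F3), with constants depending only on $\data$.
\end{proof}

\begin{prop}\label{criterion}
There is $\eps_0=\eps_0(\data)>0$ such that, if
\begin{equation}\label{small}
\mathcal N(x_0,r_0)\,\lambda(B_{r_0}(x_0))^{q-p}<\eps_0
\end{equation}
for some ball $B_{r_0}(x_0)\subset\Omega$ with $r_0\le1$, then $Du$ is H\"older continuous near $x_0$.
\end{prop}

\begin{proof}
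After a slight decrease of $r_0$, condition \eqref{small} holds with $x_0$ replaced by any point $x$ of a neighbourhood $U$ of $x_0$. We choose, in this order,
$$t:=\frac{\kappa\alpha_0}8\,,\qquad\sigma:=\min\Big\{\frac{\alpha_0}{2(q-p)},\frac{t\beta_p}2\Big\}\,,$$
then $\tau\le1/4$ with $2c_0\le\tau^{-\sigma}$, and then $\eps_0$ with $(3c_1\eps_0)^\kappa\le\tau$. Fix $x\in U$ and put $r_j:=\tau^jr_0$. A subscript $j$ on $\lambda,e,\Theta,\mathcal N$ refers to the ball $B_{r_j}(x)$.

\emph{Step 1: Before the exit time.} Let $j_*\le\infty$ be the first index for which \eqref{pqph} holds with $r=r_{j}$. For $j<j_*$ we have $\Theta_j\le3c_1\mathcal N_j\lambda_j^{q-p}$. We claim that
\begin{equation}\label{ind}
\lambda_j\le\tau^{-\sigma j}\lambda_0\,,\qquad\mathcal N_j\lambda_j^{q-p}\le\eps_0\tau^{j\alpha_0/2}\qquad\text{for }j\le j_*\,.
\end{equation}
Indeed, if \eqref{ind} holds for some $j<j_*$, then $\Theta_j^\kappa\le\tau^{1+4tj}$. Hence \eqref{dec1} gives $\lambda_{j+1}\le2c_0\lambda_j\le\tau^{-\sigma}\lambda_j$. Since $\mathcal N_{j+1}\le\tau^{\alpha_0}\mathcal N_j$ and $\sigma(q-p)\le\alpha_0/2$, we obtain \eqref{ind} for $j+1$.

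\emph{Step 2: Lipschitz bound.} Let $1\le i\le j_*$ and $j:=\lfloor(1-t)i\rfloor<i$. Apply \eqref{dec2} with $r=r_j$ and $\varrho=r_i$. We get
$$e_i\le c\big[\tau^{t\beta_pi}+\tau^{-ti+4t(1-t)i}\big]\tau^{-\sigma i}\lambda_0\le c\,\tau^{t\beta_pi/2}\lambda_0\,.$$
The gradients $\xi_i$ of the best affine approximations satisfy
$$|\xi_0|+e_0\le c\lambda_0\,,\qquad|\xi_{i+1}-\xi_i|\le c(e_i+e_{i+1})\,,\qquad\lambda_i\le2|\xi_i|+2e_i\,.$$
Summation gives $\lambda_i\le c\lambda_0$ for all $i\le j_*$. If $j_*<\infty$, Lemma \ref{pq} extends this bound to all smaller radii. As $x\in U$ is arbitrary, $|Du|\le T$ in $U$ for some $T>0$.

\emph{Step 3: Gradient continuity.} Let $\zeta$ be a cut-off function equal to one for $|z|\le2T$ and to zero for $|z|\ge3T$. Let $\Psi$ be smooth, radial and convex, with $\Psi=0$ for $|z|\le T$ and $\partial^2\Psi\approx|z|^{p-2}I$ for $|z|\ge2T$. For large $M$, the field
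$$p|z|^{p-2}z+\zeta(z)\partial G(x,z)+M\partial\Psi(z)$$
satisfies the assumptions of (F3) with $g(t)=t^{p-1}$. It agrees with $\partial F$ for $|z|\le T$, so (F3) applies to $u$ in $U$.
\end{proof}

\section{Blow-up and Theorem \ref{main1}}\label{blow}
It remains to treat the zeros at which $a$ is one-dimensional to leading order. We need a Liouville theorem.

\begin{lemma}\label{liou}
Let $m<q-p$ be a positive even integer, let $\theta\ge0$, and put
$$F_\infty(x,z):=\theta|z|^p+x_1^mG_0(z)\,,$$
where $G_0\in C^2(\R^n\setminus\{0\})$ is even and $q$-homogeneous, with $\partial^2G_0\approx|z|^{q-2}I$. Let $v\in W^{1,1}_{\rm loc}(\R^n)$ be continuous and minimize $\int F_\infty(x,Dv)\,dx$ with respect to bounded, compactly supported perturbations. Suppose that, for some $\gamma<1-m/(q-1)$ and all $R\ge1$,
$$\sup_{B_R}|v|\le cR^\gamma\,,\qquad\int_{B_R}F_\infty(x,Dv)\,dx\le cR^{n+m}\,.$$
Then $v$ is constant.
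\end{lemma}

\begin{proof}
\emph{Step 1: Regularization.} Since $m<q-1$, the weight $x_1^m$ is in $A_q$. By the weighted maximal theorem and dominated convergence, the mollifications $v_\delta$ converge to $v$ in energy on every ball.

Let $F^\eps$ be the mollification in $z$, at scale $\eps$ and with a radial kernel, of $\theta|z|^p+(x_1^m+\eps)G_0(z)$. With $\langle z\rangle:=(\eps^2+|z|^2)^{1/2}$ we have, uniformly in $\eps$,
$$\partial^2F^\eps\approx WI\,,\qquad F^\eps\approx W\langle z\rangle^2\,,\qquad W:=\theta\langle z\rangle^{p-2}+(x_1^m+\eps)\langle z\rangle^{q-2}\,.$$
Moreover, $F^\eps$ is even in $z$ and $F^\eps\ge F_\infty$.

Fix $R\ge1$ and choose $\eps=\eps(\delta)\to0$ so that
$$\int_{B_{2R}}F^\eps(x,Dv_\delta)\,dx\to\int_{B_{2R}}F_\infty(x,Dv)\,dx\,.$$
Let $w_\delta$ minimize $\int F^\eps$ in $B_{2R}$ with boundary values $v_\delta$. It is smooth in the interior \cite{LU}, and $|w_\delta|\le M:=cR^\gamma$ by truncation.

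Since $m<q-1$, H\"older's inequality shows that $w_\delta$ is bounded in $W^{1,s}(B_{2R})$ for some $s>1$. Any weak limit has the boundary values of $v$ and no larger energy. By strict convexity it is $v$.

\emph{Step 2: Tangential derivatives.} Let $e\perp e_1$ be a unit vector, $w:=w_\delta$ and $f:=\partial_ew$. Then $\divo(\partial^2F^\eps(x,Dw)Df)=0$. Evaluating $W$ at $(x,Dw)$, we have $|f\,\partial_eW|\le cW|Df|$. Let $\eta$ be a cut-off function between $B_R$ and $B_{2R}$, and put
$$I_j:=\int Wf^{2j}\eta^{2j}\,dx\,,\qquad j\ge1\,.$$
Testing with $f^{2j-1}\eta^{2j+2}$ gives
$$\int Wf^{2j-2}|Df|^2\eta^{2j+2}\,dx\le cR^{-2}I_j\,.$$
Integration by parts and the Cauchy--Schwarz inequality now yield
\begin{align*}
I_{j+1}&=-\int w\,\partial_e(Wf^{2j+1}\eta^{2j+2})\,dx\\
&\le c(j)M\int W\big(f^{2j}|Df|\eta^{2j+2}+R^{-1}|f|^{2j+1}\eta^{2j+1}\big)dx
\le c(j)\frac MR\,I_j^{1/2}I_{j+1}^{1/2}\,.
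\end{align*}
Hence $I_{j+1}\le c(j)(M/R)^{2j}I_1$. Note that $I_1\le c\int F^\eps(x,Dw)\,dx$, and that $W\ge x_1^m|f|^{q-2}$ because $q>2$. Letting $\delta\to0$ we obtain
$$\int_{B_R}x_1^m|\partial_ev|^{q+2j}\,dx\le c(j)R^{n+m-2j(1-\gamma)}\,.$$
Fix $j$ large and let $R\to\infty$. We conclude that $v=v(x_1)$.

\emph{Step 3: One dimension.} The Euler--Lagrange equation now says that
$$\big(p\theta|v'|^{p-2}+qG_0(e_1)x_1^m|v'|^{q-2}\big)v'$$
is constant. If the constant is not zero, then $v'$ has a fixed sign and $|v'|\ge x_1^{-m/(q-1)}/c$ for $x_1\ge1$. This contradicts $\gamma<1-m/(q-1)$.
\end{proof}

\begin{prop}\label{rankone}
Suppose that $0\in\Omega$ and $a(x)=a_0x_1^m+o(|x|^m)$ as $x\to0$, where $a_0>0$ and $2\le m\le k$. Then
$$\liminf_{r\to0}r^m\lambda(B_r(0))^{q-p}=0\,.$$
\end{prop}

\begin{proof}
\emph{Step 1: Choice of scales.} Suppose instead that $r^m\lambda(B_r)^{q-p}\ge\eps>0$ for all $r\le r_0$. Then $\omega(r):=\osc_{B_r}u\ge r^{1-m/(q-p)}/c$. Since $p>1$, we can fix $\gamma$ with
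$$1-\frac m{q-p}<\gamma<1-\frac m{q-1}\,.$$
As $r^{-\gamma}\omega(r)\to\infty$ for $r\to0$, there are $r_j\to0$ such that $r^{-\gamma}\omega(r)\le r_j^{-\gamma}\omega(r_j)$ for $r_j\le r\le r_0$. The functions $v_j(x):=(u(r_jx)-u(0))/\omega(r_j)$ satisfy
$$v_j(0)=0\,,\qquad\osc_{B_1}v_j=1\,,\qquad\osc_{B_R}v_j\le R^\gamma\quad\text{for }1\le R\le r_0/r_j\,.$$
By \eqref{decay}, a subsequence converges locally uniformly to a non-constant function $v$ with $\sup_{B_R}|v|\le R^\gamma$ for $R\ge1$.

\emph{Step 2: The limit integrand.} Each $v_j$ minimizes the integral of
$$F_j(x,z):=\theta_j|z|^p+r_j^{-m}G(r_jx,z)\,,\qquad\theta_j:=r_j^{-m}\lambda(B_{r_j})^{p-q}\le1/\eps\,.$$
We may assume that $\theta_j\to\theta$.

For $|z|=1$, consider the Taylor polynomial of degree $m$ of $\partial^2G(\cdot,z)$ at the origin. By \eqref{assG} it is homogeneous of degree $m$ and bounded by $cx_1^m$, so it is a multiple of $x_1^m$. The remainder is $o(|x|^m)$, uniformly in $z$. Therefore
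$$|F_j-F_\infty|\le o(1)(|z|^p+|z|^q)$$
locally uniformly in $x$, with $F_\infty$ as in Lemma \ref{liou}.

By (F1), $\limsup_j\int_{B_R}F_j(x,Dv_j)\,dx\le cR^{n+m}$ for $R\ge1$. The coefficients $r_j^{-m}a(r_j\,\cdot)$ converge to $a_0x_1^m$, and their seminorms $[\,\cdot\,]_\alpha$ tend to zero. Thus \eqref{neg} applies to them on each fixed cube, for large $j$. It follows that $Dv_j$ is locally bounded in $L^s$ for some $s>1$, and so $v\in W^{1,1}_{\rm loc}$.

Away from $\{x_1=0\}$, the gradients $Dv_j$ are locally bounded in $L^q$. By convexity,
$$\int_{B_R}F_\infty(x,Dv)\,dx\le\liminf_j\int_{B_R}F_j(x,Dv_j)\,dx\qquad\text{for every }R\,.$$

\emph{Step 3: Minimality of the limit.} Passing to a subsequence, let $\mu$ be the weak limit of the measures $F_j(x,Dv_j)\,dx$. Let $w$ be locally bounded, with locally finite energy, and equal to $v$ outside a compact set. Choose $B_R$ containing that set, with $\mu(\partial B_R)=0$. Let $\eta$ be a cut-off function between $B_R$ and $B_{R+t}$, and let $w_\delta$ be a mollification of $w$.

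We compare $v_j$ with $\eta w_\delta+(1-\eta)v_j$. With $S:=B_{R+t}\setminus B_R$, this gives
\begin{multline*}
\int_{B_R}F_j(x,Dv_j)\,dx\le\int_{B_R}F_j(x,Dw_\delta)\,dx\\
+c\int_S\big[F_j(x,Dv_j)+F_j(x,Dw_\delta)+F_j(x,(w_\delta-v_j)D\eta)\big]dx\,.
\end{multline*}
Let $j\to\infty$, then $\delta\to0$, and then $t\to0$. Since $w_\delta\to w$ in energy, and $w_\delta\to v$ uniformly on $S$, we find
$$\int_{B_R}F_\infty(x,Dv)\,dx\le\int_{B_R}F_\infty(x,Dw)\,dx\,.$$
By Lemma \ref{liou}, $v$ is constant, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $x_0\in\Omega\setminus\Sigma_a$. There are three cases.
\begin{itemize}
\item If $a(x_0)>0$, then \eqref{pqph} holds for small $r$, and Lemma \ref{pq} applies.
\item If $D^ja(x_0)=0$ for all $j\le k$, then $\mathcal N(x_0,r)=r^\alpha$, and \eqref{small} follows from \eqref{little}.
\item Otherwise $a$ vanishes at $x_0$ with order $m\le k$, and $\mathcal N(x_0,r)\le cr^m$. After a rigid motion, Proposition \ref{rankone} applies and gives \eqref{small}.
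\end{itemize}
In the last two cases we conclude by Proposition \ref{criterion}.

Now let $x_0\in\Sigma_a$ have order $m$ and leading Taylor polynomial $P$. The map $D^{m-1}a$ is of class $C^1$. Its differential at $x_0$ has kernel $\{e:\partial_eP\equiv0\}$, and this has codimension at least two by the definition of $\Sigma_a$. Hence two components of $D^{m-1}a$ have independent gradients at $x_0$. Near $x_0$, their common zero set is an $(n-2)$-dimensional $C^1$-submanifold containing all zeros of order $m$. Countably many such submanifolds cover $\Sigma_a$.

Finally, $2\le m<q-p$ at each point of $\Sigma_a$. Therefore $\Sigma_a$ is empty if $q\le p+2$.
\end{proof}

\section{Singular minimizers and Theorems \ref{main3}--\ref{main4}}\label{examples}
\subsection{A comparison argument}
We consider maps into $\R^N$, with $1\le N<n$, and write $\bar x:=(x_1,\dots,x_N)$. The group $O(N)$ acts on $\bar x$ and on the target. For $N=1$, equivariant maps are just the functions which are odd in $x_1$.

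Let $G$ be smooth for $z\ne0$, convex and $q$-homogeneous in $z$, comparable to $a(x)|z|^q$, and invariant under this action. Assume that $a$ and $G$ are homogeneous polynomials of degree $m$ in $x$. Assume also that $Z:=\{a=0\}$ is a subspace of $\{\bar x=0\}$, of codimension $d_0$ in $\R^n$, along which $a$ and $G$ are constant.

\begin{lemma}\label{comp}
Let $v=\mathsf v(x)\bar x$ be equivariant, constant along $Z$, and homogeneous of degree $\gamma\in(0,1)$. Assume that, outside $Z$, the function $\mathsf v$ is smooth and positive and $Dv\ne0$. Suppose that
\begin{equation}\label{expo}
(1-\gamma)(q-p)\ge m\,,\qquad m-(1-\gamma)(q-1)>1-d_0\,,
\end{equation}
and that
\begin{equation}\label{strict}
\langle\divo\partial G(x,Dv),\bar x\rangle\ge|\bar x|^2/c\qquad\text{on }\{\dist(x,Z)=1\}\,.
\end{equation}
For large $M$, the minimizer $u$ of \eqref{funF} in $B_1$ with boundary values $Mv$ is bounded. For every $\gamma'\in(\gamma,1]$, it fails to be of class $C^{0,\gamma'}$ near each point of $Z\cap B_1$.
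\end{lemma}

\begin{proof}
By \eqref{expo}, $v$ has finite energy. The minimizer $u$ exists and is unique by strict convexity, hence it is equivariant and parallel to $\bar x$. It is bounded: for $N=1$ by truncation, and for the model integrand by projection onto a ball. These are the only cases we use.

The field $\divo(|Dv|^{p-2}Dv)$ is smooth and equivariant outside $Z$, so it is $O(|\bar x|)$ on $\{\dist(x,Z)=1\}$. By homogeneity, \eqref{strict} and the first condition in \eqref{expo},
$$\langle\divo\partial F(x,MDv),\bar x\rangle\ge0\qquad\text{in }B_1\setminus Z$$
when $M$ is large.

Let $\varphi:=Mv-u$ where $\langle Mv-u,\bar x\rangle>0$, and $\varphi:=0$ elsewhere. This is a bounded map in $W^{1,1}_0(B_1)$ with finite energy. For $N=1$ it is the odd extension of $(Mv-u)_+$ from $\{x_1>0\}$, and for $N\ge2$ the set $\{\bar x=0\}$ is removable.

We test the last inequality with $\varphi$, cut off at distance $\varrho$ from $Z$. The error is at most $c\varrho^{d_0-1+m-(1-\gamma)(q-1)}$, which tends to zero by \eqref{expo}. Subtracting the equation of $u$ gives
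$$\int_{\{\varphi\ne0\}}\langle\partial F(x,MDv)-\partial F(x,Du),MDv-Du\rangle\,dx\le0\,.$$
Hence $\varphi=0$, that is, $\langle u,\bar x\rangle\ge M\mathsf v|\bar x|^2$ almost everywhere. Since $u$ is odd in $\bar x$ and $v$ has degree $\gamma$, the assertion follows.
\end{proof}

\subsection{Proof of Theorem \ref{main3}(ii)}
After decreasing $\gamma$, it suffices to apply Lemma \ref{comp} with some $\gamma\le1-2/(q-p)$. Write $x=(x_1,y)$ and $z=(z_1,z')$, and define
$$a:=x_1^2+\delta^2|y|^2\,,\qquad G:=a|z|^q+\frac{q\delta^2}\gamma\,x_1z_1\langle y,z'\rangle|z|^{q-2}\,,\qquad v:=x_1a^{(\gamma-1)/2}\,.$$
Since $\delta^2|x_1||y|\le\delta a$, the second term of $G$ has Hessian at most $c(q)\gamma^{-1}\delta a|z|^{q-2}$ in operator norm, for every $n$. We fix $\delta=\delta(q,\gamma,\eps)$ so small that \eqref{assG} and the closeness assertion hold.

For $x_1>0$ we have $x_1\partial_1v\ge\gamma v$ and $D_yv=-(1-\gamma)\delta^2(v/a)y$. A direct computation gives $\partial_{z'}G(x,Dv)=\Phi y$, where
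\begin{align*}
\Phi&=q\delta^2|Dv|^{q-2}\Big[\frac{x_1\partial_1v}\gamma\Big(1+(q-2)\frac{|D_yv|^2}{|Dv|^2}\Big)-(1-\gamma)v\Big]\\
&\ge q\gamma\delta^2|Dv|^{q-2}v\,.
\end{align*}
Consequently,
$$\divo\partial G(x,Dv)=(n-1)\Phi+\big\{\langle y,D_y\Phi\rangle+\partial_1[\partial_{z_1}G(x,Dv)]\big\}\,.$$
Away from the origin, $\Phi$ and the term in braces are smooth functions of $(x_1,|y|^2)$. They are odd in $x_1$ and do not depend on $n$. On the unit half-sphere the right-hand side is therefore at least $((n-1)/c-c)x_1$, with $c$ independent of $n$. For large $n$ this gives \eqref{strict}, and \eqref{expo} holds with $m=2$, $d_0=n$. \qed

\subsection{Proof of Theorem \ref{main3}(i)}
We write $y:=x_2$ and $r^2:=x_1^2+y^2=a$. We first solve a limit problem corresponding to $q=\infty$.

\emph{Step 1: A log-convex profile.} Fix a smooth, radial, convex function $\mathsf c$ on $\R^{n-1}$. We require $\mathsf c=0$ for $|\xi|\le5$, $D^2\mathsf c>0$ for $|\xi|>5$, and $\mathsf c=|\xi|^2/2-\mathrm{const}$ for $|\xi|\ge8$. Let $\chi$ be a radial cut-off function equal to one for $|\xi|\le6$ and to zero for $|\xi|\ge7$. For $\xi=(\xi_2,\dots,\xi_n)$ and small $\eps,\eta>0$, put
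\begin{align*}
Q(x,\xi)&:=r^2+\chi(\xi)\big(2\eps x_1y\xi_2+3\eps^2y^2\xi_2^2\big)\,,\\
\mathsf G(x,\xi)&:=e^{(1-\eta)\mathsf c(\xi)+\eta|\xi|^2/2}\,Q(x,\xi)\,.
\end{align*}
For $|\xi|\le6$ and small $\eps$,
$$Q\,\partial^2_{\xi_2}Q-(\partial_{\xi_2}Q)^2=\eps^2y^2\big[6Q-4(x_1+3\eps y\xi_2)^2\big]\ge0\,.$$
For $|\xi|\ge6$, the Hessian of $\log Q$ is $O(\eps)$, while $\mathsf c$ is uniformly convex. Hence $D^2_\xi\log\mathsf G>0$ whenever $r>0$, $\eps$ is small and $0<\eta<1/2$.

\emph{Step 2: A subsolution of the limit problem.} For $x_1>0$ we have
$$y\arctan(x_1/y)=\tfrac\pi2|y|-y\arctan(y/x_1)\,.$$
Let $\rho$ be smooth, even and convex, with $\rho(t)=|t|$ for $|t|\ge1$. Define $S$ by replacing $|y|$ on the right-hand side with $\eps^2x_1\rho(t)$, where $t:=y/(\eps^2x_1)$, and extend it as an odd function of $x_1$. Then $S$ is one-homogeneous and smooth on $\R^2\setminus\{0\}$. For a constant $K\ge1$ with $K\eps\le1$, let
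$$\phi:=-(2+\eps)x_1\log r-(2+\eps+K\eps)S\,,\qquad\xi_2:=\partial_y\phi\,.$$

We estimate on the half-circle $\{r=1,\ x_1>0\}$. There
$$\partial_yS=\tfrac\pi2\rho'(t)-\arctan(y/x_1)-x_1y\,.$$
This gives $|\xi_2|<5$ when $K\eps$ is small. It also gives $|\xi_2|+|y\,\partial_y\xi_2|\le cx_1$ and $|\partial_1\xi_2|\le c$, with $c$ independent of $\eps$ and $K$.

Next, $\partial_1S=y^2/r^2+\eps^2\zeta$, where $\zeta:=\frac\pi2(\rho(t)-t\rho'(t))$. The function $\zeta$ is supported in $\{|y|\le\eps^2x_1\}$, and $|\zeta|+|\partial_1\zeta|+|y\,\partial_y\zeta|\le c$. Thus
$$r^2e^{\partial_1\phi}=e^{-2-\eps}e^{\eps\Xi}\,,\qquad\Xi:=-\log r-Ky^2/r^2-(2+\eps+K\eps)\eps\zeta\,.$$
Consider the expression
$$\mathcal L:=\partial_1\big(e^{\partial_1\phi}\,\mathsf G\big)+\partial_y\big(e^{\partial_1\phi}\,\partial_{\xi_2}\mathsf G\big)\,,$$
where $\mathsf G$ and $\partial_{\xi_2}\mathsf G$ are evaluated at $\xi=(\xi_2,0,\dots,0)$. For $\eta=0$, the bounds above give
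\begin{align*}
e^{2+\eps}\mathcal L&=\eps\big[\partial_1\Xi+\partial_1(2x_1y\xi_2/r^2)+\partial_y(2x_1y/r^2)\big]+O_K(\eps^2x_1)\\
&\ge\eps x_1\big[(-1+2Ky^2)-c|y|+(2-4y^2)-c(K)\eps\big]\,.
\end{align*}
We choose $K$ large and then $\eps$ small, so that the last bracket is at least $1/2$. Now $\mathcal L$ is odd in $x_1$ and depends smoothly on $\eta$. We can therefore fix $\eta>0$ so that $\mathcal L\ge x_1/c$ on the half-circle.

\emph{Step 3: Finite $q$.} With $\xi:=qz'/z_1$, define
$$G(x,z):=(z_1^2+q|z'|^2)^{q/2}\,e^{-|\xi|^2/2}\,\mathsf G(x,\xi)\,.$$
For $|\xi|\ge8$ this is a constant multiple of $r^2(z_1^2+q|z'|^2)^{q/2}$, and this formula also defines $G$ for $z_1=0$. For $|\xi|\le9$ we have $G=|z_1|^q\mathsf G_q(x,\xi)$, where
$$\mathsf G_q:=(1+|\xi|^2/q)^{q/2}e^{-|\xi|^2/2}\,\mathsf G\to\mathsf G\quad\text{smoothly as }q\to\infty\,.$$
For large $q$, the function $\log\mathsf G_q$ has a positive definite Hessian in $\xi$ when $r>0$, and hence so does $\mathsf G_q^{1/q}$. The Hessian of the one-homogeneous function $|z_1|\mathsf G_q^{1/q}$ is then positive semidefinite, with kernel spanned by $z$. So $\partial^2G>0$ for $r>0$, and \eqref{assG} follows by homogeneity and compactness. The required symmetries are clear from the formula.

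Let $v:=x_1\exp(\phi/(qx_1))$. The quotient $\phi/x_1$ is smooth and even in $x_1$ on $\R^2\setminus\{0\}$, and $v$ has degree $\gamma=1-(2+\eps)/q$. As $q\to\infty$ we have, smoothly near the unit circle,
$$(\partial_1v)^{q-1}\to e^{\partial_1\phi}\,,\qquad q\,\partial_yv/\partial_1v\to\partial_y\phi\,.$$
For $z_1>0$ and $|\xi|\le9$,
$$q^{-1}\partial_{z_1}G=z_1^{q-1}\big(\mathsf G_q-q^{-1}\langle\xi,D_\xi\mathsf G_q\rangle\big)\,,\qquad q^{-1}\partial_{z_2}G=z_1^{q-1}\partial_{\xi_2}\mathsf G_q\,.$$
Hence $q^{-1}\divo\partial G(x,Dv)\to\mathcal L$ smoothly near the unit circle. All these functions are odd in $x_1$, so \eqref{strict} holds for large $q$. Conditions \eqref{expo}, with $m=d_0=2$, also hold for large $q$. Lemma \ref{comp} concludes the proof. \qed

\subsection{Proof of Theorem \ref{main4}}
Write $x=(\bar x,y)\in\R^N\times\R$. Put $s:=|\bar x|^2$ and $t:=T^2y^2$, with $T>0$ to be chosen, and $\eps:=1/(q-p)$. Define
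$$a:=s^2-st+t^2\,,\qquad\psi:=-\log a-\frac t{2(s+t)}\,,\qquad v:=e^{\eps\psi}\bar x\,.$$
The map $v$ has degree $\gamma=1-4\eps$. Conditions \eqref{expo} hold for small $\eps$, with $m=4$ and $d_0=N+1$. We verify \eqref{strict}. By homogeneity we may work on $\{s+t=1\}$.

With $W:=a|Dv|^{q-2}$, differentiation gives
\begin{gather*}
|Dv|^2=e^{2\eps\psi}\big(N+4\eps s\,\partial_s\psi+\eps^2s|D\psi|^2\big)\,,\qquad\divo(WDv)=W\mathcal B\,v\,,\\
\mathcal B=2\partial_s\log W+\eps\big(\Delta\psi+4\partial_s\psi+\langle D\log W,D\psi\rangle\big)+\eps^2|D\psi|^2\,.
\end{gather*}
Since $q-2=1/\eps+p-2$, we have, up to an additive constant,
$$\log W=\omega+\eps\big((p-2)\psi+\omega_1\big)+O(\eps^2)\,,\qquad\omega:=-\frac t{2(s+t)}+\frac2Ns\,\partial_s\psi\,.$$
Here $\omega_1$ is a smooth zero-homogeneous function of $(s,t)$, and the expansion holds in $C^1$ with respect to $(s,t)$. Therefore
$$\mathcal B=2\partial_s\omega+\eps\mathcal B_1+O(\eps^2)\,,\qquad\mathcal B_1:=\Delta\psi+2p\,\partial_s\psi+2\partial_s\omega_1+\langle D\omega,D\psi\rangle\,.$$

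The $s$-derivative of a smooth zero-homogeneous function of $(s,t)$ vanishes at $t=0$. Hence $2\partial_s\omega\ge t-ct/N$, with an absolute constant $c$. We fix $N$ so that $2\partial_s\omega\ge t/2$.

Near $t=0$ we have $\psi=-2\log s+t/(2s)+O(t^2)$. At $(s,t)=(1,0)$ we also have $D\omega=0$ and $\partial_s\omega_1=0$, so that
$$\mathcal B_1=T^2-4(N-2)-4p\,.$$
We fix $T$ so that this number is at least one. Then $\mathcal B_1\ge1-ct$ on $\{s+t=1\}$, and
$$\mathcal B\ge t/2+\eps(1-ct)-c\eps^2\ge\eps/2$$
for small $\eps$, that is, for large $q$. This proves \eqref{strict}, and Lemma \ref{comp} applies. \qed

\end{document}
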